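\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,esint,mathrsfs,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\F}{\mathbb F}
\newcommand{\galg}{\mathfrak g}
\newcommand{\U}{\mathcal U}
\newcommand{\M}{\mathcal M}
\newcommand{\Nm}{\mathcal N}
\newcommand{\B}{\mathscr B}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Rank-one theorem and convex functions]
{A maximal rank-one theorem and second derivatives of convex functions in Carnot groups}
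\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every Carnot group, the horizontal gradient of a convex function has locally bounded variation, and we deduce Alexandrov's theorem on second order differentiability. Both facts were known in groups of step two. The main tool is a strong $L^1$ maximal inequality that quantifies G.~Alberti's rank-one theorem.
\end{abstract}

\maketitle

\section{Introduction}
The gradient of a convex function is a basic example of a map with bounded variation (BV): the distributional Hessian of a convex function $u$ on $\R^n$ is positive semidefinite, hence it is a measure. Two classical theorems describe this measure. By the theorem of Busemann, Feller and Alexandrov, its absolutely continuous part provides a second order Taylor expansion of $u$ at almost every point. By the rank-one theorem of G.~Alberti \cite{Alb}, which holds for the derivative of any BV map, the polar of its singular part is a matrix of rank one.

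Let now $\G$ be a {\em Carnot group} and let $X_1,\dots,X_m$ be a left-invariant basis of the first layer $\galg_1$ of its Lie algebra (see Section \ref{sec:prel}). Following \cite{DGN,LMS}, a continuous function $u$ on an open set $\Omega\subset\G$ is called {\em convex} if, for all $x\in\Omega$ and $X\in\galg_1$, the function $t\mapsto u(x\exp(tX))$ is convex on each interval where it is defined. The symmetrized horizontal Hessian
\[
D_H^2u:=\Big(\tfrac12(X_iX_ju+X_jX_iu)\Big)_{i,j=1,\dots,m},
\]
whose trace we denote by $\Delta_Hu$, is then a positive semidefinite measure. However,
\[
X_iX_ju=(D_H^2u)_{ij}+\tfrac12[X_i,X_j]u,
\]
and convexity imposes no sign on the commutators. Are they measures? In other words, does $\nabla_Hu:=(X_1u,\dots,X_mu)$ belong to the space $BV_{H,loc}$ of maps $v$ whose horizontal derivative $D_Hv:=(X_1v,\dots,X_mv)$ is a Radon measure?

This question dates from the beginning of the theory. L.~Ambrosio and V.~Magnani \cite{AM} and Magnani \cite{Mag} showed that an affirmative answer implies Alexandrov's theorem in $\G$. The answer is affirmative in Heisenberg groups, by work of C.~E.~Guti\'errez and A.~Montanari \cite{GM} (see also \cite{GT}), and in all groups of step two, by work of D.~Danielli, N.~Garofalo, D.-M.~Nhieu and F.~Tournier \cite{DGNT} (see also \cite{Tru}). These papers prove that $[X_i,X_j]u\in L^2_{loc}$ by means of an integral identity of Monge--Amp\`ere type. In higher step the identity contains further terms with no sign and, to our knowledge, the question has remained open. Our first main result answers it in all Carnot groups.

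\begin{theorem}\label{thm:convex}
For every $s\geq2$ there exists $p=p(s)>1$ with the following property. If $u$ is convex in an open subset $\Omega$ of a Carnot group $\G$ of step $s$, then $[X_i,X_j]u\in L^p_{loc}(\Omega)$ for all $i,j$, and
\begin{equation}\label{eq:main}
\Big(\fint_{B(x,r)}|[X_i,X_j]u|^p\Big)^{1/p}\leq\frac{C(\G)}{r^2}\sup_{B(x,8r)}|u|
\qquad\text{if }B(x,8r)\subset\Omega.
\end{equation}
In particular $\nabla_Hu\in BV_{H,loc}(\Omega,\R^m)$. The singular part of $D_H\nabla_Hu$ equals $\xi\otimes\xi\,(\Delta_Hu)^{\rm sing}$ for some Borel map $\xi:\Omega\to\mathbb S^{m-1}$.
\end{theorem}

\begin{corollary}\label{cor:alex}
Let $u$ be convex in an open subset $\Omega$ of any Carnot group. Then for a.e.\ $x\in\Omega$ there is a polynomial $P_x$ of homogeneous degree at most two such that
\[
u(xy)=P_x(y)+o\big(d(0,y)^2\big)\qquad\text{as }y\to0.
\]
\end{corollary}

The link with the rank-one theorem is the following. Calder\'on--Zygmund theory bounds $[X_i,X_j]u$ by $\Delta_Hu$ only in weak $L^1$, and the loss comes from the balls where the Hessian is large. One can reduce to the free Carnot group with two generators. There, if the Hessian is almost of rank one on a ball, a suitable automorphism makes it small without changing the commutator. We thus need to know that large Hessians are mostly close to rank one, at positive scales and with uniform bounds.

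The rank-one theorem for $BV_H$ maps was proved by S.~Don, A.~Massaccesi and D.~Vittone \cite{DMV} in a class of groups containing the Heisenberg groups $\mathbb H^n$, $n\geq2$. Recently G.~De~Philippis, A.~Gervani, Massaccesi and Vittone \cite{DGMV} proved it in all Carnot groups, by extending the structure theorem of De~Philippis and F.~Rindler \cite{DPR}. These results concern singular parts, and they give no estimate for smooth functions. Our second main result provides one.

For a matrix $\la$, let $\varrho(\la)$ be its Euclidean distance from the matrices of rank at most one. For a measure $\nu$ and a ball $B=B(z,r)$, of Haar measure $|B|$, set $RB:=B(z,Rr)$ and
\[
[\nu]_B:=\frac1{|B|}\int_B\Big(1-\frac{d(z,y)}r\Big)\,d\nu(y).
\]

\begin{theorem}\label{thm:max}
For every Carnot group $\G$ there exists $R>1$ with the following property. Let $\Omega\subset\G$ be open and let $\nu$ be a finite measure on $\Omega$ of the form $\nu=D_Hu$, $u\in L^1_{loc}(\Omega,\R^d)$, or of the form $\nu=D_H^2u$, $u\in L^1_{loc}(\Omega)$. For $\ep>0$ define
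\[
\Nm_\ep\nu(x):=\sup\Big\{\big(\varrho([\nu]_B)-\ep\,[|\nu|]_{RB}\big)^+:\ x\in B,\ RB\Subset\Omega\Big\}.
\]
Then
\[
\int_\Omega\Nm_\ep\nu\leq C(\G,d,\ep)\,|\nu|(\Omega).
\]
\end{theorem}

Thus the maximal function, which is not bounded on $L^1$, becomes so once the almost rank-one averages are discarded. Theorem \ref{thm:max} implies the rank-one theorem of \cite{DGMV} (see Corollary \ref{cor:rank1}), and to our knowledge it is new even in $\R^n$. Other quantitative forms of the Euclidean theory can be found in \cite{ADHRS,DGPR}.

The proof of Theorem \ref{thm:max} has three ingredients. The first is algebraic: matrices of rank at least two lead to differential systems of finite type (Lemma \ref{lem:relations}). The second is the positivity argument of \cite{DPR}, which is also used in \cite{DGMV}. The third is a martingale estimate, in the spirit of \cite{ASW}, which takes the place of the blow-up. The renormalization by automorphisms in the proof of Theorem \ref{thm:convex} is modelled on the regularity theory for the Monge--Amp\`ere equation, see e.g.\ \cite{DFS}.

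One may ask whether Theorem \ref{thm:convex} holds with $p=2$, as it does in step two. The following result, proved in Appendix \ref{sec:app}, shows that this fails in step three and that no exponent $p>1$ works in all steps.

\begin{theorem}\label{thm:examples}
{\rm(i)} On the Engel group there is a convex function $u$ such that $[X_1,X_2]u\notin L^q_{loc}$ for some $q<2$.

{\rm(ii)} For every $q>1$ there are a free Carnot group of rank two and a convex function $u$ on it such that $[X_1,X_2]u\notin L^q_{loc}$.
\end{theorem}

We do not know the best exponent in the Engel group, nor whether Theorem \ref{thm:convex} extends to general H\"ormander vector fields.

\section{Preliminaries on Carnot groups}\label{sec:prel}
\subsection{Algebraic facts}
A Carnot group of step $s$ and rank $m$ is a connected and simply connected Lie group $\G$ whose Lie algebra splits as $\galg=\galg_1\oplus\dots\oplus\galg_s$, where $\dim\galg_1=m$, $[\galg_1,\galg_j]=\galg_{j+1}$ and $\galg_{s+1}=\{0\}$. We use exponential coordinates and denote the identity by $0$. The Lebesgue measure $|\cdot|$ is left- and right-invariant. The dilations $\de_r$ act on $\galg_j$ as multiplication by $r^j$, and $|\de_rE|=r^Q|E|$ where $Q:=\sum_jj\dim\galg_j$.

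For a word $\al\in\{1,\dots,m\}^N$ we set $|\al|:=N$ and $X^\al:=X_{\al_1}\cdots X_{\al_N}$. These operators span a space $\U_N$, and $\U=\bigoplus_N\U_N$ is the algebra of left-invariant differential operators. Let $\mathcal P_N$ be the finite dimensional space of polynomials of homogeneous degree less than $N$. It is annihilated by $\U_N$, and it is invariant under left translations and under automorphisms preserving the layers. For every smooth $f$ there is $P\in\mathcal P_N$ with $X^\al P(0)=X^\al f(0)$ for $|\al|<N$; see \cite[Chapter 1]{FS}.

The next lemma is known in various forms, see e.g.\ \cite{ALD}. We include the standard representation-theoretic proof. The subscript $\mathbb C$ denotes complexification.

\begin{lemma}\label{lem:ideal}
Let $Y_1,\dots,Y_l$ span $(\galg_1)_{\mathbb C}$ and let $k\geq1$. Then the left ideal $J:=\sum_j\U_{\mathbb C}Y_j^k$ contains $\U_N$ for all large $N$.
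\end{lemma}
\begin{proof}
Consider the module $V:=\U_{\mathbb C}/J$, generated by the class $v$ of $1$. Let $\mathcal S$ be the set of elements of $\galg_{\mathbb C}$ that act locally nilpotently on $V$. For $Y\in\galg_{\mathbb C}$ the derivation $\mathrm{ad}_Y$ is locally nilpotent on $\U_{\mathbb C}$, and
\begin{equation}\label{eq:binom}
Y^aP=\sum_{b=0}^a\binom ab(\mathrm{ad}_Y^bP)\,Y^{a-b}\qquad\text{for }P\in\U_{\mathbb C}.
\end{equation}
Hence $Y_j\in\mathcal S$. If $W\in\mathcal S$, then $e^{t\,\mathrm{ad}_{Y_j}}W$ acts on $V$ as $e^{tY_j}We^{-tY_j}$, so it belongs to $\mathcal S$ too. The span of $\mathcal S$ is therefore invariant under every $\mathrm{ad}_{Y_j}$, and it must be all of $\galg_{\mathbb C}$. Choose a basis $W_1,\dots,W_n\in\mathcal S$. By the Poincar\'e--Birkhoff--Witt theorem $V$ is spanned by the vectors $W_1^{a_1}\cdots W_n^{a_n}v$, and only finitely many of them are nonzero. Being graded and finite dimensional, $V$ vanishes in all large degrees.
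\end{proof}

From now on $\B$ is either the operator $D_H$ acting on $\R^d$-valued maps, or the operator $D_H^2$ acting on real functions. Accordingly, $\mathbb V$ is the space of $d\times m$ matrices or of symmetric $m\times m$ matrices.

\begin{lemma}\label{lem:relations}
For every $\ep>0$ there are $N,H\geq1$ with the following property. If $\la\in\mathbb V$, $|\la|\leq1$ and $\varrho(\la)\geq\ep$, then there are linear forms $L_{\al\be}$ on $\mathbb V$, of norm at most $H$, such that
\[
X^\al f=\sum_{|\be|=N}X^\be L_{\al\be}(\la f-\B u)\qquad\text{for }|\al|=N
\]
and for all distributions $u$ and $f$.
\end{lemma}
\begin{proof}
Let $\mathcal R_N$ be the finite dimensional space of families $(L_\be)_{|\be|=N}$ of linear forms such that $\sum_\be X^\be L_\be\B=0$. Define
\[
\Theta_{\la,N}:\mathcal R_N\to\U_N,\qquad(L_\be)\mapsto\sum_\be L_\be(\la)X^\be.
\]
We need $\Theta_{\la,N}$ to have a right inverse, bounded uniformly in $\la$. If $\Theta_{\la,N}$ is onto, then so is $\Theta_{\la,N+1}$, and $\Theta_{\la',N}$ has a uniformly bounded right inverse for $\la'$ near $\la$. By compactness it suffices to show that, for a fixed $\la$ of rank at least two, $\Theta_{\la,N}$ is onto for some $N$.

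Call an operator {\em negligible} if it has the form $\sum_\be X^\be L_\be\B$ with $L_\be(\la)=0$ for all $\be$. It is enough to find a linear form $\ell$ with $\ell(\la)=1$ such that $X^\al\ell\B$ is negligible whenever $|\al|$ is large: the difference of the two expressions for $X^\al\ell\B$ is then an element of $\mathcal R_{|\al|}$ with image $X^\al$. Complex forms $L_\be$ are allowed, because we can take real parts.

Let $\B=D_H^2$. In suitable complex coordinates the quadratic form of $\la$ is $z_1^2+\dots+z_k^2$ with $k\geq2$, so its null vectors span $(\galg_1)_{\mathbb C}$. For each null vector $Y$ the operator $Y^2$ is negligible. By Lemma \ref{lem:ideal}, any $\ell$ with $\ell(\la)=1$ will do.

Let $\B=D_H$. We may assume that the first two rows of $\la$ are independent. Choose a basis $Y_1,\dots,Y_m$ of $\galg_1$ such that the $i$-th row, $i=1,2$, takes the value $\de_{ij}$ on $Y_j$. Then $Y_ju_1$ (for $j\geq2$), $Y_1u_2$ and $Y_1u_1-Y_2u_2$ are negligible. By \eqref{eq:binom} we have $Y_1^sY_2\in\U Y_1$, so that
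\[
Y_1^{s+1}u_1=Y_1^s(Y_1u_1-Y_2u_2)+Y_1^sY_2u_2
\]
is negligible as well (a similar commutation is used in \cite{VSY}). Lemma \ref{lem:ideal} with $k=s+1$ shows that we can take $\ell(D_Hu):=Y_1u_1$.
\end{proof}

\subsection{Metric facts}
We denote by $d$ the Carnot--Carath\'eodory distance for which $X_1,\dots,X_m$ are orthonormal. It is left-invariant, homogeneous and geodesic. Balls are open, and $B_r:=B(0,r)$. The uncentered maximal operator $\M\tau(x):=\sup_{B\ni x}|\tau|(B)/|B|$ is of weak type $(1,1)$ and bounded on $L^2$.

Let $\tau$ be a finite measure, $t>0$, $\kappa\geq2$ and $O:=\{\M\tau>t\}$. By the $5r$-covering lemma, any subset of $O$ can be covered by {\em Whitney balls} $W_j=B(x_j,r_j)$, centered in that subset and with $r_j=d(x_j,\G\setminus O)/5\kappa$, such that
\begin{equation}\label{eq:whitney}
\begin{gathered}
\text{the balls $\kappa W_j\subset O$ have bounded overlap, and}\\
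\text{$|\tau|(B)\leq Ct|B|$ for each ball $B$ of radius $\geq r_j$ that meets $\kappa W_j$.}
\end{gathered}
\end{equation}
The constants depend only on $\G$ and $\kappa$.

A {\em dyadic system} is a sequence, indexed by $k\in\mathbb Z$, of nested partitions of $\G$ into Borel sets called cubes; each cube of generation $k$ contains a ball, and is contained in a ball, of radius comparable to $c^k$, for a fixed $c\in(0,1)$. By \cite[Theorem 4.1]{HK} there are finitely many dyadic systems and a constant $R$ such that
\begin{equation}\label{eq:cubes}
\text{for every ball $B$, one of the systems has a cube $S$ with $3B\subset S\subset\tfrac R2B$.}
\end{equation}
This is the constant $R$ of Theorem \ref{thm:max}.

We write $\phi_r(y):=r^{-Q}\phi(\de_{1/r}y)$. For a standard mollifier $\rho$, the regularization $u^\eta(x):=\int\rho_\eta(y)u(yx)\,dy$ commutes with left-invariant operators and preserves convexity. If $\nu=\B u$ is a measure, then $\B u^\eta\rightharpoonup\nu$ and $|\B u^\eta|\rightharpoonup|\nu|$ locally.

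\section{A singular integral and nonnegative functions}\label{sec:sing}
In this section $N\geq1$ is fixed and constants depend on $\G$ and $N$. We set
\[
f\star\phi(x):=\int f(xy)\phi(y)\,dy.
\]

\begin{definition}
Let $g=(g_{\al\be})_{|\al|=|\be|=N}$ be bounded with compact support. A continuous function $f$ is {\em controlled by $g$} in an open set if $X^\al f=\sum_\be X^\be g_{\al\be}$ there, in the sense of distributions, whenever $|\al|=N$.
\end{definition}

\begin{lemma}\label{lem:T}
There exist $\phi\in C_c^\infty(B_1)$ and a linear operator $T$, bounded on $L^2$, with the following properties.
\begin{itemize}
\item[(i)] If $f$ is controlled by $g$ in $B_3$, then $f=f\star\phi+Tg$ a.e.\ in $B_2$, and there is $P\in\mathcal P_N$ such that $|f\star\phi-P|\leq C\|g\|_1$ in $B_2$.
\item[(ii)] If $b$ has zero integral and vanishes outside $B(z,r)$, then $|Tb(x)|\leq Cr\|b\|_1\,d(x,z)^{-Q-1}$ for $d(x,z)\geq2r$.
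\item[(iii)] $\int_{\{\M g\leq t\}}|Tg|^2\leq Ct\|g\|_1$ for all $t>0$. In particular, $T$ is of weak type $(1,1)$.
\item[(iv)] If $\chi\in C_c^\infty(\G)$, then $T^*\chi$ is continuous with compact support.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\mathscr D_j$ be the span of the functions $X^\al\psi$ with $|\al|=j$ and $\psi\in C_c^\infty(\G)$. A test function with zero integral is the divergence of a compactly supported vector field. Expanding this field in a left-invariant frame, whose elements are divergence-free, we see that the test function belongs to $\mathscr D_1$. Let $\Lambda\psi:=\psi_{1/2}$. For $|\al|=j$ we get
\[
(\Lambda-2^{-j})X^\al\psi=2^{-j}X^\al(\Lambda\psi-\psi)\in\mathscr D_{j+1}.
\]
Hence $\phi:=\prod_{j=1}^{N-1}\frac{\Lambda-2^{-j}}{1-2^{-j}}\,\rho$ has integral one and $(\Lambda-1)\phi\in\mathscr D_N$. So we can write
\[
\phi_{1/2}-\phi=\sum_{|\al|=N}(X^\al)^*\psi^\al,
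\]
and after a dilation all these functions are supported in $B_1$. The functions $\theta^{\al\be}:=(X^\be)^*\psi^\al$ have zero integral. Define
\[
Tg:=\sum_{k=0}^\infty\sum_{\al,\be}g_{\al\be}\star\theta^{\al\be}_{2^{-k}}.
\]
The convolution of two of these kernels, or of their adjoints, with indices $k$ and $k'$ has $L^1$ norm at most $C2^{-|k-k'|}$. By the Cotlar--Stein lemma \cite[Chapter VII]{Stein} the series converges strongly to a bounded operator on $L^2$. The kernel of $T$ has horizontal gradient bounded by $Cd(0,y)^{-Q-1}$, which gives (ii). The $k$-th term of $T^*\chi$ is uniformly $O(2^{-k})$, which gives (iv).

Let us prove (i). For $x\in B_2$ and $r\leq1$, integration by parts gives
\[
f\star(\phi_{r/2}-\phi_r)(x)=\sum_{\al,\be}g_{\al\be}\star\theta^{\al\be}_r(x).
\]
Summing over $r=2^{-k}$ we obtain the first assertion. Next, for $|\al|=N$,
\[
X^\al(f\star\phi)(x)=\int\big((\mathrm{Ad}_{y^{-1}}X^\al)f\big)(xy)\,\phi(y)\,dy,
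\]
and $\mathrm{Ad}_{y^{-1}}X^\al$ is a combination of words of length at least $N$ with coefficients polynomial in $y$. Integrating by parts, we find $|X^\al(f\star\phi)|\leq C\|g\|_1$ in $B_2$. Now subtract the Taylor polynomial $P\in\mathcal P_N$ of $f\star\phi$ at $0$ and integrate $N$ times along geodesics issuing from $0$.

To prove (iii), cover $O:=\{\M g>t\}$ by Whitney balls with $\kappa=2$ and split $O$ into disjoint sets $E_j\subset W_j$. Put
\[
b_j:=g1_{E_j}-\frac{1_{W_j}}{|W_j|}\int_{E_j}g,\qquad h:=g-\sum_jb_j.
\]
Then $|h|\leq Ct$ and $\|h\|_1\leq\|g\|_1$, so that $\|Th\|_2^2\leq Ct\|g\|_1$. Since $\|b_j\|_1\leq Ct|W_j|$, by (ii) we have $\sum_j|Tb_j|\leq Ct\,\Sigma$ outside $O$, where $\Sigma(x):=\sum_j(1+d(x,x_j)/r_j)^{-Q-1}$. For every $\psi\geq0$,
\[
\int\Sigma\,\psi\leq C\sum_j\int_{W_j}\M\psi\leq C|O|^{1/2}\|\psi\|_2.
\]
Hence $\|t\Sigma\|_2^2\leq Ct^2|O|\leq Ct\|g\|_1$, and (iii) follows.
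\end{proof}

The next lemma is a variant of the positivity argument in \cite{DPR}. The point is that $g$ need not be small in $L^1$.

\begin{lemma}\label{lem:positive}
For all $H\geq1$ and $\gamma>0$ there is $\eta>0$ with the following property. Let $f\geq0$ be controlled by $g$ in $B_3$, with $\int_{B_3}f\leq H$. Assume that $g=h+\sum_jb_j$ in $L^2$, where $b_j$ has zero integral and vanishes outside a ball $W_j$, and
\[
\|h\|_1\leq\eta,\qquad\sum_j|W_j|\leq\eta,\qquad\sum_j\|b_j\|_1\leq H.
\]
Then $\int_{B_1\cap\bigcup_jW_j}f\leq\gamma$.
\end{lemma}
\begin{proof}
Fix $\chi\in C_c^\infty(B_2)$ with $0\leq\chi\leq1$ and $\chi=1$ on $B_1$. In $B_2$ we have $f=f\star\phi+Tg$ and $|f\star\phi|\leq CH$. Since $f\geq0$, it follows that $(Tg)^-\leq\min\{|Tg|,CH\}$ there. Using $|Tg|=Tg+2(Tg)^-$ we get
\[
\int_{B_1\cap\bigcup_jW_j}f\leq CH\eta+\int g\cdot T^*\chi+2\int_{B_2}\min\{|Tg|,CH\}.
\]
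The balls $W_j$ have radius at most $C\eta^{1/Q}$, so the second term is at most $C\eta+H\omega(C\eta^{1/Q})$, where $\omega$ is the modulus of continuity of $T^*\chi$. For $\kappa\geq2$, the weak type estimate for $Th$ and Lemma \ref{lem:T}(ii) give
\[
\int_{B_2}\min\{|Tg|,CH\}\leq CH\sqrt\eta+CH\Big|\bigcup_j\kappa W_j\Big|+\sum_j\int_{\G\setminus\kappa W_j}|Tb_j|.
\]
The right-hand side is at most $CH(\sqrt\eta+\kappa^Q\eta+\kappa^{-1})$. Choose first $\kappa$ large and then $\eta$ small.
\end{proof}

\section{The maximal rank-one theorem}\label{sec:max}

\begin{proof}[Proof of Theorem \ref{thm:max}]
Constants may depend on $\G$, $d$ and $\ep$. By regularization and Fatou's lemma, applied on open sets that exhaust $\Omega$, we can assume that $\nu$ has a smooth density $M=\B u\in L^1(\Omega)$. Extend $M$ by zero, set $\mu:=|M|$ and write $\mu(E):=\int_E\mu$. For a cube $S$ define
\[
\la_S:=\frac1{\mu(S)}\int_SM,\qquad V(S):=\sum_{S'\text{ child of }S}|\la_{S'}-\la_S|^2\mu(S'),
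\]
with $\la_S:=0$ if $\mu(S)=0$. In each dyadic system the matrices $\la_S$ form a martingale with respect to $\mu$, bounded by $1$. Orthogonality of its increments yields
\begin{equation}\label{eq:orth}
\sum_SV(S)\leq\mu(\Omega).
\end{equation}

For $i\in\mathbb Z$, let $\mathcal F_i$ be the family of balls $B$ such that
\[
RB\Subset\Omega,\qquad\varrho([M]_B)>\ep[\mu]_{RB},\qquad2^i<[\mu]_B\leq2^{i+1}.
\]
To each of them we associate a cube $S_B$ as in \eqref{eq:cubes}. We claim that there is $\de=\de(\G,d,\ep)\in(0,1)$ such that, for every $B\in\mathcal F_i$ of radius $r$,
\begin{equation}\label{eq:claim}
\de\,2^ir^Q\leq\mu\big(S_B\cap\{\de\leq2^{-i}\mu\leq\de^{-1}\}\big)
+\sum_{\substack{S\subset S_B\\ \de\leq2^{-i}\mu(S)/|S|\leq\de^{-1}}}V(S).
\end{equation}
The sum runs over $S_B$ and its descendants in the same system.

{\em Step 1: the claim implies the theorem.} The balls of $\mathcal F_i$ have bounded radii. Choose $\mathcal F_i'\subset\mathcal F_i$ such that the balls $RB$, $B\in\mathcal F_i'$, are disjoint and the balls $5RB$ cover $\bigcup\mathcal F_i$. Since $\varrho([M]_B)\leq[\mu]_B$,
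\[
\int\Nm_\ep\nu\leq\sum_i2^{i+1}\Big|\bigcup\mathcal F_i\Big|\leq C\sum_i\sum_{B\in\mathcal F_i'}2^i|B|.
\]
Now apply \eqref{eq:claim}. A given point, or a given cube, contributes to its right-hand side for at most $1+2\log_2(1/\de)$ values of $i$, and for at most one $B\in\mathcal F_i'$ for each $i$. We conclude by \eqref{eq:orth}.

{\em Step 2: proof of the claim.} After a translation, a dilation and a multiplication of $u$ by a constant, we can assume that $B=B_1$ and $i=0$. Write $S_0:=S_B$ and $\la:=\la_{S_0}$. The definition of $\mathcal F_0$ gives
\begin{equation}\label{eq:norm}
|B_1|\leq\mu(B_1)\leq\mu(S_0)\leq C,\qquad\varrho([M]_B)\geq\ep R^{-Q}[\mu]_B.
\end{equation}
Suppose that \eqref{eq:claim} fails. We show that this is impossible if $\de$ is small.

Consider the maximal descendants $S$ of $S_0$ such that $\mu(S)/|S|\notin[\de,\de^{-1}]$, and call them stopping cubes. By \eqref{eq:norm}, $S_0$ is not one of them. Let $\mathcal H$ be the family of stopping cubes with $\mu(S)>|S|/\de$. The other stopping cubes have total mass at most $\de|S_0|$. At the points of $S_0$ lying in no stopping cube we have $\de\leq\mu\leq\de^{-1}$ by continuity. Therefore
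\begin{equation}\label{eq:conc}
\mu\Big(S_0\setminus\bigcup\mathcal H\Big)\leq C\de,\qquad\sum_{S\in\mathcal H}|S|\leq C\de.
\end{equation}
All cubes of $S_0$ that are not contained in a stopping cube occur in the sum in \eqref{eq:claim}. By orthogonality, then,
\[
\sum_{S\in\mathcal H}|\la_S-\la|^2\mu(S)\leq\de.
\]
It follows that
\begin{equation}\label{eq:decomp}
1_{S_0}(\la\mu-M)=h+\sum_{S\in\mathcal H}b_S,\qquad b_S:=1_S(\la_S\mu-M),
\end{equation}
where each $b_S$ has zero integral, $\sum_S\|b_S\|_1\leq C$ and $\|h\|_1\leq C\sqrt\de$.

The cubes of $\mathcal H$ have diameter at most $C\de^{1/Q}$. Integrating \eqref{eq:decomp} against the Lipschitz weight in the definition of $[\,\cdot\,]_B$, we find
\[
\big|\la[\mu]_B-[M]_B\big|\leq C(\sqrt\de+\de^{1/Q}).
\]
By \eqref{eq:norm}, $\varrho(\la)\geq\ep R^{-Q}/2$ when $\de$ is small. Let $N$ and $L_{\al\be}$ be given by Lemma \ref{lem:relations}; the number $N$ and the bound on $L_{\al\be}$ do not depend on $\de$. Since $B_3\subset S_0$, the function $\mu$ is controlled in $B_3$ by
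\[
g_{\al\be}:=L_{\al\be}\big(1_{S_0}(\la\mu-M)\big).
\]
Enclose each $S\in\mathcal H$ in a ball of comparable measure. By \eqref{eq:conc} and \eqref{eq:decomp}, Lemma \ref{lem:positive} applies for small $\de$ and gives $\mu(B_1\cap\bigcup\mathcal H)\leq|B_1|/2$. Hence $\mu(B_1)\leq|B_1|/2+C\de$, which contradicts \eqref{eq:norm}.
\end{proof}

For $\nu=D_Hu$ the following consequence is \cite[Theorem 1.1]{DGMV}.

\begin{corollary}\label{cor:rank1}
If $\nu$ is as in Theorem \ref{thm:max}, then $d\nu/d|\nu|$ has rank one almost everywhere with respect to the singular part of $|\nu|$.
\end{corollary}
\begin{proof}
Otherwise there is a unit matrix $\la$ with $\varrho(\la)>0$ and the following property. For every $\de\in(0,1)$ there are a compact Lebesgue null set $F$ and an open set $U$, with $F\subset U\Subset\Omega$, such that the restriction $\tau$ of $|\nu|$ to $F$ is nonzero and the restriction $\sigma$ of $|\nu-\la\tau|$ to $U$ has mass at most $\de^2\tau(F)$.

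Being singular, $\tau$ is concentrated on $\{\M\tau>t\}$ for every $t$. By \eqref{eq:whitney} this set has measure at least $c\,\tau(F)/t$, with $c=c(\G)>0$. On the other hand $|\{\M\sigma>\de t\}|\leq C\de\,\tau(F)/t$. For small $\de$, the set $E_t:=\{\M\tau>t,\ \M\sigma\leq\de t\}$ thus has measure at least $c\,\tau(F)/2t$.

Given $x\in E_t$, consider the balls $B'\ni x$ with $\tau(B')>t|B'|$. Choose one whose radius exceeds half the supremum of their radii, and let $B:=2B'$. Then $[\tau]_B\geq2^{-Q-1}t$ and $[\tau]_{RB}\leq t$. If $t$ is large then $RB\subset U$, and so
\[
\varrho([\nu]_B)\geq(2^{-Q-1}\varrho(\la)-\de)\,t,\qquad[|\nu|]_{RB}\leq2t.
\]
For $\de$ and $\ep$ small we get $\Nm_\ep\nu\geq\ep t$ on $E_t$ for all large $t$. This contradicts the integrability of $\Nm_\ep\nu$.
\end{proof}

\section{Second derivatives of convex functions}\label{sec:convex}
We first work in the free Carnot group $\F$ of rank two and step $s\geq2$, and we set $Z:=[X_1,X_2]$. Every $A\in GL(2,\R)$ induces an automorphism $\Phi_A$ of $\F$ that sends $X_j$ to $\sum_iA_{ij}X_i$. It is Lipschitz, with constant equal to the operator norm of $A$. If $\widetilde w(y):=w(x\Phi_Ay)$, then
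\begin{equation}\label{eq:cov}
D_H^2\widetilde w(y)=A^T\,D_H^2w(x\Phi_Ay)\,A,\qquad Z\widetilde w(y)=\det A\;Zw(x\Phi_Ay).
\end{equation}
A {\em box} is a set of the form $x\Phi_A(B_1)$.

\begin{proposition}\label{prop:apriori}
There exist $p>1$ and $C$, depending only on $s$, such that $\|Zw\|_{L^p(B_1)}\leq C\sup_{B_5}|w|$ for every smooth convex function $w$ on $B_5\subset\F$.
\end{proposition}
\begin{proof}
The parameters $\ep\in(0,1)$ and $p\in(1,2]$ will be chosen at the end. Constants $C$ depend only on $s$, and constants $C_\ep$ only on $s$ and $\ep$. None of them depends on $p$.

By Lemma \ref{lem:ideal} we can fix $N\geq1$ such that $\U_NZ\subset\U_NX_1^2+\U_NX_2^2$. Set
\[
\osc(f,E):=\min_{P\in\mathcal P_N}\int_E|f-P|^p.
\]
By compactness, $\sup_{B_1}|P|\leq C\int_G|P|$ for all $P\in\mathcal P_N$ and all $G\subset B_1$ with $|G|\geq|B_1|/2$. Since $\mathcal P_N$ is invariant under the maps $y\mapsto x\Phi_Ay$, for every box $E$ we obtain
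\begin{equation}\label{eq:remez}
\int_E|f|^p\leq C\int_{E\cap G}|f|^p+C\osc(f,E)\qquad\text{if }|E\cap G|\geq|E|/2.
\end{equation}

{\em Step 1: the quantity to be estimated.} Adding a small multiple of $x_1^2+x_2^2$, we may assume that the given function, which we call $w_0$, satisfies $D_H^2w_0\geq c_0\Id$ for some $c_0>0$. Let $\mathcal W$ be the family of all positive multiples of the functions $y\mapsto w_0(x\Phi_Ay)$ with $x\Phi_A(B_4)\subset B_4$. Define
\[
K:=\sup_{w\in\mathcal W}\frac{\osc(Zw,B_1)}{\big(\int_{B_4}\Delta_Hw\big)^p}.
\]
This is finite by \eqref{eq:cov}, because $Zw_0$ is bounded on $B_4$ and $\tr(A^TA)\geq2|\det A|$. We will prove that $K\leq C_\ep$ for suitable $\ep$ and $p$.

Fix $w\in\mathcal W$ with $\int_{B_4}\Delta_Hw=1$ and let $\mu:=1_{B_4}\Delta_Hw$. By convexity $|D_H^2w|\leq\mu$ in $B_4$. By our choice of $N$, the function $Zw$ is controlled in $B_3$ by some $g$ with $|g|\leq C\mu$. Lemma \ref{lem:T}(i) and (iii) provide $P\in\mathcal P_N$ such that $f:=Zw-P$ satisfies
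\begin{equation}\label{eq:good}
\int_{B_2\cap\{\M\mu\leq t'\}}|f|^p\leq C(1+t')\qquad\text{for all }t'>0.
\end{equation}

{\em Step 2: choice of a level.} For $t>0$, cover $B_1\cap\{\M\mu>t\}$ by Whitney balls $W_j=B(x_j,r_j)$ with $\kappa=4R$. We have $t\sum_j|W_j|\leq C$. Hence there is $t_0=t_0(s)\geq1$ such that $4RW_j\Subset B_2$ for all $j$ if $t\geq t_0$. Call $W_j$ {\em flat} if
\[
\varrho\big([D_H^2w]_{4W_j}\big)\leq\ep t.
\]
By \eqref{eq:whitney} we have $[\mu]_{4RW_j}\leq C_1t$ with $C_1=C_1(s)$. Thus the function $\Nm:=\Nm_{\ep/2C_1}(D_H^2w)$, computed in $\Omega=B_4$, is at least $\ep t/2$ on every non-flat ball. Theorem \ref{thm:max} gives
\[
\sum_{i\in\mathbb Z}2^i\,|\{\Nm\geq\ep2^{i-1}\}|\leq\frac4\ep\int\Nm\leq C_\ep.
\]
Consequently we can fix $t=2^i$ such that
\begin{equation}\label{eq:level}
t_0\leq t\leq C_\ep\qquad\text{and}\qquad t\sum_{W_j\text{ not flat}}|W_j|\leq\ep.
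\end{equation}

{\em Step 3: renormalization.} For a positive semidefinite $2\times2$ matrix, $\varrho$ is the least eigenvalue. So, if $W_j$ is flat, there is a unit vector $e\in\R^2$ such that $\int_{2W_j}\langle D_H^2w\,e,e\rangle\leq C\ep t|W_j|$. In this case we set
\[
A_j:=\frac{r_j}4\big(e\otimes e+\sqrt\ep\;e^\perp\otimes e^\perp\big),\qquad a_j:=\sqrt\ep.
\]
If $W_j$ is not flat, we set $A_j:=\frac{r_j}4\Id$ and $a_j:=1$. Let
\[
\sigma_j:=\frac{\tr(A_j^T\,D_H^2w\,A_j)}{\det A_j}\geq0.
\]
In the flat case $\sigma_j=\ep^{-1/2}\langle D_H^2w\,e,e\rangle+\ep^{1/2}\langle D_H^2w\,e^\perp,e^\perp\rangle$. In both cases, therefore,
\begin{equation}\label{eq:gain}
\int_{2W_j}\sigma_j\leq Ca_jt|W_j|.
\end{equation}

Take a maximal $1$-separated subset of $\Phi_{A_j}^{-1}(W_j)$ and map it back by $\Phi_{A_j}$. This gives a family $\mathcal E_j$ of boxes $E=x\Phi_{A_j}(B_1)$, $x\in W_j$, that covers $W_j$. The sets $E^*:=x\Phi_{A_j}(B_4)$ are contained in $2W_j$, and their overlap is bounded by a constant independent of $\ep$. The Jacobian $J_j$ of $\Phi_{A_j}$ is at least $|W_j|/C_\ep$.

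The function $w(x\Phi_{A_j}\cdot)$ belongs to $\mathcal W$. By \eqref{eq:cov} and the definition of $K$,
\[
\osc(Zw,E)\leq KJ_j^{1-p}\Big(\int_{E^*}\sigma_j\Big)^p\qquad\text{for }E\in\mathcal E_j.
\]
Summing over $E$ and using \eqref{eq:gain}, we get
\[
\sum_{E\in\mathcal E_j}\osc(Zw,E)\leq KJ_j^{1-p}\big(Ca_jt|W_j|\big)^p\leq CK(C_\ep t)^{p-1}a_jt|W_j|.
\]
By \eqref{eq:level} we have $\sum_ja_jt|W_j|\leq C\sqrt\ep$ and $t\leq C_\ep$. Hence
\begin{equation}\label{eq:bad}
\sum_j\sum_{E\in\mathcal E_j}\osc(Zw,E)\leq C\sqrt\ep\;C_\ep^{p-1}K.
\end{equation}

{\em Step 4: absorption.} Let $t'>Ct$ with $C$ as in \eqref{eq:whitney}. If a ball meets $2W_j$ and the mean of $\mu$ on it exceeds $t'$, then its radius is less than $r_j$ and it lies in $4W_j$. The weak type estimate thus gives
\[
|2W_j\cap\{\M\mu>t'\}|\leq C\frac t{t'}|W_j|.
\]
We can therefore choose $t'\in[t,C_\ep]$ so that $G:=\{\M\mu\leq t'\}$ contains at least half of each box of $\bigcup_j\mathcal E_j$. These boxes cover $B_1\setminus G$, lie in $B_2$ and have bounded overlap. By \eqref{eq:remez}, \eqref{eq:good} and \eqref{eq:bad},
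\[
\osc(Zw,B_1)\leq\int_{B_1}|f|^p\leq C_\ep+C\sqrt\ep\;C_\ep^{p-1}K.
\]
Choose $\ep$ so that $C\sqrt\ep\leq1/4$, and then $p>1$ so that $C_\ep^{p-1}\leq2$. Taking the supremum over $w$ we find $K\leq C_\ep+K/2$, that is, $K\leq2C_\ep$.

Finally, since $\Delta_Hw_0\geq0$, integration against a cut-off function gives $\int_{B_4}\Delta_Hw_0\leq C\sup_{B_5}|w_0|$. Hence $\|Zw_0-P_0\|_{L^p(B_1)}\leq C\sup_{B_5}|w_0|$ for some $P_0\in\mathcal P_N$. Testing $Zw_0-P_0$ against finitely many functions of $C_c^\infty(B_1)$ that separate the elements of $\mathcal P_N$, we get the same bound for $P_0$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
By translation and dilation, it suffices to prove \eqref{eq:main} for the ball $B_1$. By regularization and weak compactness in $L^p$, we may assume that $u$ is smooth and convex in $B_7$. For $i\neq j$ let $\pi:\F\to\G$ be the homomorphism that sends the two generators to $X_i$ and $X_j$; it is $1$-Lipschitz. For $x\in B_2$ the function $w(y):=u(x\pi(y))$ is convex on the ball $B_5^\F$ of $\F$, and $Zw(y)=([X_i,X_j]u)(x\pi(y))$. By Proposition \ref{prop:apriori},
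\[
\int_{B_1^\F}|[X_i,X_j]u|^p(x\pi(y))\,dy\leq C\sup_{B_7}|u|^p.
\]
We integrate over $x\in B_2$. As the Lebesgue measure is right-invariant and $B_2\,\pi(y)\supset B_1$ for $y\in B_1^\F$, this proves \eqref{eq:main}.

It follows that each $X_iX_ju$ is a Radon measure, and that $D_H\nabla_Hu$ and $D_H^2u$ have the same singular part. Its polar is symmetric and positive semidefinite, and it has rank one by Corollary \ref{cor:rank1}. So it has the form $\xi\otimes\xi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:alex}]
This implication is due to Magnani \cite{Mag}; we recall the argument. Since $\nabla_Hu\in BV_{H,loc}$, by \cite{AM} for a.e.\ $x$ there is a polynomial $P_x$ of homogeneous degree at most two such that
\[
\fint_{B_r}|u(xy)-P_x(y)|\,dy=o(r^2).
\]
Write $P_x=P'+P''$, where $P'$ has degree at most one and $P''$ is homogeneous of degree two. The functions $u_r(y):=r^{-2}\big(u(x\de_ry)-P'(\de_ry)\big)$ are convex and converge to $P''$ in $L^1_{loc}(\G)$ as $r\to0$. A family of convex functions that is bounded in $L^1_{loc}$ is locally uniformly bounded and locally equi-Lipschitz \cite{DGN,Mag}. Hence $u_r\to P''$ locally uniformly, which is the assertion.
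\end{proof}

\appendix
\section{Convex functions with poorly integrable commutators}\label{sec:app}
In this appendix all groups have rank two and $Z:=[X_1,X_2]$. For $1<q\leq2$ and $\varphi\in C_c^\infty$ we set
\[
\mathscr Q_q(\varphi):=\int\Big(\det D_H^2\varphi-\frac{2-q}4(\Delta_H\varphi)^2\Big).
\]

\begin{lemma}\label{lem:iterate}
Assume that every lower triangular $A\in GL(2,\R)$ induces an automorphism $\Phi_A$ of $\G$, and that $\mathscr Q_q(\varphi)>0$ for some $\varphi\in C_c^\infty(\G)$. Then there is a convex function $u$ on $\G$ such that $Zu\notin L^q(B_1)$.
\end{lemma}
\begin{proof}
After a dilation, $\varphi$ is supported in $B_1$. Since $\int\Delta_H\varphi=0$, as $t\to0$
\[
\int_{B_1}\det(\Id+tD_H^2\varphi)^{q/2}=|B_1|+\frac q2\,t^2\mathscr Q_q(\varphi)+O(t^3).
\]
Replacing $\varphi$ by a small multiple, we can assume that
\[
\Id+D_H^2\varphi>0\qquad\text{and}\qquad\fint_{B_1}\det(\Id+D_H^2\varphi)^{q/2}>\gamma>1.
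\]
Also $c:=\frac12\fint_{B_1}|Z\varphi|^q>0$, because $\varphi$ is nonzero and has compact support.

We construct smooth functions $u_k$ with $D_H^2u_k>0$, starting from $u_0:=(x_1^2+x_2^2)/2$. Let $I_k:=\int_{B_1}(\det D_H^2u_k)^{q/2}$. Given $u_k$ and $\tau>0$, choose finitely many disjoint open sets $U_l\subset B_1$ and positive definite matrices $\Lambda_l$ such that
\[
D_H^2u_k\geq\Lambda_l\text{ on }U_l\qquad\text{and}\qquad\sum_l|U_l|(\det\Lambda_l)^{q/2}\geq(1-\tau)I_k.
\]
Choose lower triangular matrices $A_l$ with $A_l^T\Lambda_lA_l=\Id$. By Vitali's theorem, a fraction $1-\tau$ of $U_l$ can be filled by finitely many disjoint boxes $x\Phi_{rA_l}(B_1)\subset U_l$, with the numbers $r$ as small as we wish. On each box we add to $u_k$ the function $y\mapsto r^2\varphi(\Phi_{rA_l}^{-1}(x^{-1}y))$, and we call the result $u_{k+1}$.

By \eqref{eq:cov}, on such a box
\[
A_l^T\,D_H^2u_{k+1}\,A_l\geq\Id+D_H^2\varphi,\qquad|Z(u_{k+1}-u_k)|=(\det\Lambda_l)^{1/2}|Z\varphi|,
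\]
where the derivatives of $\varphi$ are evaluated at the corresponding point of $B_1$. For small $\tau$ we obtain
\[
I_{k+1}\geq\gamma I_k\qquad\text{and}\qquad\int_{B_1}|Z(u_{k+1}-u_k)|^q\geq cI_k.
\]
Hence the norms $\|Zu_k\|_{L^q(B_1)}$ are unbounded.

At each stage pick $\psi_k\in C_c^\infty(B_1)$ with $\|\psi_k\|_{q'}\leq1$ and $\int\psi_kZu_k\geq\frac12\|Zu_k\|_{L^q(B_1)}$. We are free to require
\[
\|u_{k+1}-u_k\|_\infty\leq2^{-k-1}\Big(1+\max_{j\leq k}\|Z\psi_j\|_1\Big)^{-1}.
\]
Then $u_k$ converges uniformly to a convex function $u$, and $\langle Zu,\psi_k\rangle\geq\frac12\|Zu_k\|_{L^q(B_1)}-1$ for every $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:examples}(i)]
The Engel algebra has a basis $X_1,X_2,Z,W$ whose only nonzero brackets are $[X_1,X_2]=Z$ and $[X_1,Z]=W$. Lower triangular matrices induce automorphisms. For $\varphi\in C_c^\infty$ let $a:=X_1\varphi$ and $b:=X_2\varphi$, so that $Z\varphi=X_1b-X_2a$. Then
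\[
\det D_H^2\varphi=X_1a\,X_2b-X_1b\,X_2a-\tfrac14(Z\varphi)^2,
\]
and the first two terms on the right have integral $-\int a\,Zb=\int b\,Za$. Since $Zb=X_2Z\varphi$ and $Za=X_1Z\varphi-W\varphi$, this integral equals both $\int X_2a\,Z\varphi$ and $-\int X_1b\,Z\varphi-\int b\,W\varphi$. Averaging the two expressions, we get
\[
\mathscr Q_2(\varphi)=-\frac34\int(Z\varphi)^2-\frac12\int X_2\varphi\;W\varphi.
\]
Identities of this kind underlie \cite{GM,GT,DGNT}.

Take a smooth function $\zeta$ with $Z\zeta=0$, $X_2\zeta=1$ and $W\zeta=-1$ at the origin. Let $\varphi:=\chi\sin(k\zeta)$, where $\chi\neq0$ is a cut-off function supported close to the origin. Then $\mathscr Q_2(\varphi)\geq ck^2-Ck>0$ for large $k$. Hence $\mathscr Q_q(\varphi)>0$ for some $q<2$, and Lemma \ref{lem:iterate} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:examples}(ii)]
We may assume that $q\leq2$. By Lemma \ref{lem:iterate} it suffices to find $\varphi$ with $\mathscr Q_q(\varphi)>0$ on some free group $\F$. The idea is that linear functions on the sphere of unit quaternions have horizontal Hessian proportional to the identity, and that this situation can be approximated by nilpotent ones.

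Call a vector field on $\R^k$ or $\mathbb T^k:=(\R/2\pi\mathbb Z)^k$ {\em triangular} if it has the form $\sum_lc_l(\theta_1,\dots,\theta_{l-1})\partial_{\theta_l}$ with smooth $c_l$. Such fields are complete and divergence-free, and they form a Lie algebra. We define $D_H^2$ and $\mathscr Q_q$ for any pair $V_1,V_2$ of them, using normalized measure on $\mathbb T^k$.

{\em Step 1: a model on a torus.} Let $a_1:=\mathbf i$ and $a_2:=\mathbf j$. Given triangular fields $V_1,V_2$ on $\mathbb T^k$ and a smooth map $F$ from $\mathbb T^k$ to the unit quaternions, define imaginary quaternions $e_1,e_2$ by
\[
V_iF=a_iF+Fe_i,
\]
and set $\mathsf E:=\sum_i\int|e_i|^2$ and $\mathsf D:=\sum_{i,j}\int|V_je_i|^2$. We start from $k=0$, $V_i=0$ and $F=1$, so that $|e_i|=1$.

Suppose that $|e_i|\leq1$. For $n\in\{\mathbf i,\mathbf j,\mathbf k\}$ add a variable $\theta$ and put
\[
V_i':=V_i-\langle e_i,n\rangle\partial_\theta,\qquad F':=F\exp(\theta n).
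\]
If $\perp$ denotes the component orthogonal to $n$, then $e_i'=\exp(-\theta n)\,e_i^\perp\exp(\theta n)$. Consequently
\[
|e_i'|=|e_i^\perp|\leq1,\qquad|V_j'e_i'|\leq|(V_je_i)^\perp|+2|e_i|.
\]
We use $(x+y)^2\leq\frac98x^2+9y^2$ and average over the three choices of $n$. The average of $\mathsf E'$ is $\frac23\mathsf E$, and that of $\mathsf D'$ is at most $\frac34\mathsf D+72\,\mathsf E$. So, for some $n$,
\[
\mathsf D'+864\,\mathsf E'\leq\tfrac34(\mathsf D+864\,\mathsf E).
\]
By iteration we can make $\mathsf D+\mathsf E$ arbitrarily small. Since $a_ia_j+a_ja_i=-2\de_{ij}$, the four real components $F^c$ of $F$ satisfy
\[
\|D_H^2F^c+F^c\,\Id\|_2^2\leq C(\mathsf D+\mathsf E).
\]
As $\sum_c(F^c)^2=1$, the sum $\sum_c\mathscr Q_q(F^c)$ tends to $1-(2-q)>0$. Thus at some stage one component $F^c$ has $\mathscr Q_q(F^c)>0$.

{\em Step 2: transference.} Lift $V_1,V_2$ and $F^c$ to $\R^k$ and let $\psi:=\chi(\cdot/L)F^c$, where $\chi$ is a nonzero cut-off function. Then $L^{-k}\mathscr Q_q(\psi)\to\mathscr Q_q(F^c)\int\chi^2$ as $L\to\infty$. Fix $L$ so that $\mathscr Q_q(\psi)>0$. This inequality persists if the coefficients of $V_1,V_2$ are replaced by polynomials in the same variables that are close enough in $C^1$ on the support of $\psi$.

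Now give the variables $\theta_l$ integer weights, increasing so fast that $V_1$ and $V_2$ strictly lower the weighted degree of polynomials. All brackets longer than the largest weight then vanish. So, for some $s\geq2$, the fields $V_1,V_2$ generate a measure-preserving right action $\theta\cdot y$ of the free group $\F$ of step $s$ on $\R^k$. Take a nonzero $\chi'\in C_c^\infty(\F)$ and set $\varphi_\theta(y):=\chi'(\de_{1/L}y)\,\psi(\theta\cdot y)$. By Fubini's theorem,
\[
L^{-Q}\int_{\R^k}\mathscr Q_q(\varphi_\theta)\,d\theta\longrightarrow\mathscr Q_q(\psi)\int_\F(\chi')^2>0\qquad\text{as }L\to\infty.
\]
Hence $\mathscr Q_q(\varphi_\theta)>0$ for some $L$ and $\theta$, as required.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Alb} G.~Alberti, Rank one property for derivatives of functions with bounded variation. {\em Proc. Roy. Soc. Edinburgh Sect. A} 123 (1993).
\bibitem{AM} L.~Ambrosio and V.~Magnani, Weak differentiability of BV functions on stratified groups. {\em Math. Z.} 245 (2003).
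\bibitem{ALD} G.~Antonelli and E.~Le~Donne, Polynomial and horizontally polynomial functions on Lie groups. {\em Ann. Mat. Pura Appl.} 201 (2022).
\bibitem{ADHRS} A.~Arroyo-Rabasa, G.~De~Philippis, J.~Hirsch, F.~Rindler and A.~Skorobogatova, Higher integrability for measures satisfying a PDE constraint. {\em Trans. Amer. Math. Soc.} 377 (2024).
\bibitem{ASW} R.~Ayoush, D.~Stolyarov and M.~Wojciechowski, Sobolev martingales. {\em Rev. Mat. Iberoam.} 37 (2021).
\bibitem{DGN} D.~Danielli, N.~Garofalo and D.-M.~Nhieu, Notions of convexity in Carnot groups. {\em Comm. Anal. Geom.} 11 (2003).
\bibitem{DGNT} D.~Danielli, N.~Garofalo, D.-M.~Nhieu and F.~Tournier, The theorem of Busemann--Feller--Alexandrov in Carnot groups. {\em Comm. Anal. Geom.} 12 (2004).
\bibitem{DFS} G.~De~Philippis, A.~Figalli and O.~Savin, A note on interior $W^{2,1+\ep}$ estimates for the Monge--Amp\`ere equation. {\em Math. Ann.} 357 (2013).
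\bibitem{DGPR} G.~De~Philippis, L.~Gennaioli, A.~Pigati and F.~Rindler, Scale-invariant bounds on thin sets for measures satisfying a first-order PDE and the anisotropic Michael--Simon inequality. arXiv:2609.34573.
\bibitem{DGMV} G.~De~Philippis, A.~Gervani, A.~Massaccesi and D.~Vittone, $\mathscr A$-free measures and the rank-one theorem in Carnot groups. arXiv:2609.25895.
\bibitem{DPR} G.~De~Philippis and F.~Rindler, On the structure of $\mathscr A$-free measures and applications. {\em Ann. of Math.} 184 (2016).
\bibitem{DMV} S.~Don, A.~Massaccesi and D.~Vittone, Rank-one theorem and subgraphs of BV functions in Carnot groups. {\em J. Funct. Anal.} 276 (2019).
\bibitem{FS} G.~B.~Folland and E.~M.~Stein, {\em Hardy spaces on homogeneous groups}. Princeton University Press, 1982.
\bibitem{GT} N.~Garofalo and F.~Tournier, New properties of convex functions in the Heisenberg group. {\em Trans. Amer. Math. Soc.} 358 (2006).
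\bibitem{GM} C.~E.~Guti\'errez and A.~Montanari, On the second order derivatives of convex functions on the Heisenberg group. {\em Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 3 (2004).
\bibitem{HK} T.~Hyt\"onen and A.~Kairema, Systems of dyadic cubes in a doubling metric space. {\em Colloq. Math.} 126 (2012).
\bibitem{LMS} G.~Lu, J.~J.~Manfredi and B.~Stroffolini, Convex functions on the Heisenberg group. {\em Calc. Var. Partial Differential Equations} 19 (2004).
\bibitem{Mag} V.~Magnani, Lipschitz continuity, Aleksandrov theorem and characterizations for H-convex functions. {\em Math. Ann.} 334 (2006).
\bibitem{Stein} E.~M.~Stein, {\em Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}. Princeton University Press, 1993.
\bibitem{Tru} N.~S.~Trudinger, On Hessian measures for non-commuting vector fields. {\em Pure Appl. Math. Q.} 2 (2006).
\bibitem{VSY} J.~Van~Schaftingen and P.-L.~Yung, Limiting Sobolev and Hardy inequalities on stratified homogeneous groups. {\em Ann. Fenn. Math.} 47 (2022).
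\end{thebibliography}

\end{document}
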